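\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\G}{\mathcal G}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newcommand{\bfi}[1]{\textbf{\textit{#1}}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Rough Schr\"odinger maps]{One-dimensional Schr\"odinger Maps at and below the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the maps $u:\RR\to\Sp$ with $u_x\in H^{-1}$ to which the Schr\"odinger map flow extends continuously. They are the tangent vectors of the curves that do not retrace themselves; in particular corners are allowed. We deduce global well-posedness, with unconditional uniqueness, for large data in the critical class $u_x\in H^{-1/2}$, and ill-posedness in the classes $u_x\in H^{s-1}$, $0\le s<\frac12$. We also prove equivalence with the cubic NLS down to, but excluding, the critical exponent. The critical well-posedness result holds on the circle as well.
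\end{abstract}
\maketitle

\section{Introduction}

A Schr\"odinger map from the line into the sphere is a solution $u:\RR\times\RR\to\Sp\subset\RR^3$ of
\begin{equation}\tag{SM}
u_t=u\times u_{xx}=\p_x(u\times u_x).
\end{equation}
It is the unit tangent of a curve $\gamma$, its \emph{filament}, which moves by the binormal flow $\gamma_t=\gamma_x\times\gamma_{xx}$. For a frame $\{e,u\times e\}$ of $u^{-1}T\Sp$ and $q=q_1+iq_2$, write $q\cdot e=q_1e+q_2\,u\times e$. The frame system
\begin{equation}\tag{FS}
\begin{aligned}
u_x&=q\cdot e, &\qquad e_x&=-q_1u,\\
u_t&=(iq_x)\cdot e, & e_t&=-\operatorname{Re}(iq_x)\,u-\tfrac12|q|^2\,u\times e
\end{aligned}
\end{equation}
is the Hasimoto transformation. It matches smooth solutions of (SM) with those of
\begin{equation}\tag{NLS}
q_t=i\big(q_{xx}+\tfrac12|q|^2q\big).
\end{equation}

Weak solutions of finite energy go back to Sulem, Sulem and Bardos \cite{SSB}, and global well-posedness for $u_x\in H^1$ to Chang, Shatah and Uhlenbeck \cite{CSU}. Nahmod, Shatah, Vega and Zeng \cite[Theorem 3.1]{NSVZ} built a weak solution of (SM) from any $q$ that is a limit of smooth solutions, with $q$ converging in $L^2_\loc$ and $|q|^2$ in $L^2_tH^{-1}$. Their map is unique, up to rotations, among the maps with the same $q$. They proposed as a goal to solve the Cauchy problem, and to prove equivalence, when $u_x$ scales like $\dot H^{-1/2}$ or like a Dirac mass.

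On the side of (NLS) the Sobolev theory is now complete. Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved that the flow extends continuously to $H^\sigma$ for $\sigma>-\frac12$. This fails in $H^{-1/2}$ (see \cite[Appendix A]{HKV} and the references there) and at a Dirac mass \cite{KPV}. On the side of (SM), a single corner has a self-similar evolution \cite{GRV}, and Banica and Vega constructed solutions from perturbed corners and from polygonal lines \cite{BV15,BV20}. Jerrard and Smets \cite{JS12,JS15} constructed generalized flows of closed curves, and proved uniqueness and stability when one of the two solutions compared is regular. To our knowledge, continuous dependence at the critical regularity was open, and so was uniqueness among all weak solutions, even in the energy class.

We work in the metric spaces
\[
X^s=\{u:\RR\to\Sp\ ;\ u_x\in H^{s-1}(\RR)\},\qquad 0\le s\le1,
\]
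with distance $\|u_x-\tilde u_x\|_{H^{s-1}}+\|u-\tilde u\|_{L^2(0,1)}$. The energy space is $X^1$, the critical space is $X^{1/2}$, and $X^0$ contains all maps of bounded variation. Our main result, Theorem \ref{main}, says that \emph{the flow extends continuously to $u_0\in X^0$ if and only if the filament of $u_0$ has no tree-like piece}, and that every weak solution with such data coincides with the extension. Every simple curve with tangent in $X^0$ qualifies. It follows that (SM) is globally well-posed in $X^s$ exactly when $s\ge\frac12$ (Theorem \ref{sob}). For $s>\frac12$ all weak solutions with data in $X^s$ correspond to solutions of (NLS), with no approximation hypothesis on the map (Theorem \ref{equiv}). At $s=\frac12$, and at a corner, the two Cauchy problems differ: the map depends continuously on its data and $q$ does not.

The proof replaces (FS) by Takhtajan's frame system with a spectral parameter \cite{Ta}. This system makes sense for every weak solution, and its solution is an entire function of the parameter. We compare two maps by applying the maximum principle to the quotient of their frames. This is a quantitative form of the Liouville argument of inverse spectral theory; see for instance \cite{Be}. The estimate is governed by the logarithm of the transmission coefficient. Its use to control rough Sobolev norms comes from \cite{KVZ,KT}, and its use to obtain equicontinuity follows \cite{HKV}.

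Section \ref{frame} constructs the frames. Section \ref{defect} studies the transmission coefficient and relates it to the geometry of the filament. The three theorems are stated and proved in Section \ref{sphere}, and Section \ref{epi} treats periodic maps.

We always write $z=\kappa+i\tau$, and matrices carry the operator norm. Integrability in time is meant on compact intervals. A map is called \emph{smooth} if $u_x\in H^k$ for all $k$. Smooth data have global smooth solutions, which conserve $\|u_x\|_{L^2}$ \cite{CSU}, \cite[Proposition 3.1]{NSVZ}.

\section{Frame System}\label{frame}

\subsection*{\bfi{Weak solutions}}
Recall that $H^{1/2}\cap L^\infty$ is an algebra. If $u\in H^{1/2}_\loc$ and $|u|\le1$, we define $v=u\times u_x$ by $\la v,\varphi\ra=\la u_x,\varphi\times u\ra$. Denoting by $[u]_y$ the $H^{1/2}$ seminorm on $(y-2,y+2)$, we have
\begin{equation}\label{v}
\|v\|_{H^{-1}(y-1,y+1)}\lesssim[u]_y+[u]_y^2 .
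\end{equation}
A \emph{local weak solution} on an interval $I\ni0$ is a weak-$*$ continuous map $u:I\to L^\infty(\RR,\RR^3)$ such that $|u|=1$ a.e.\ in $I\times\RR$, $u\in L^2_tH^{1/2}_\loc$, and $u_t=v_x$ in distributions. It is a \emph{weak solution} if moreover
\begin{equation}\label{decay}
\lim_{|y|\to\infty}\int_J[u(t)]_y^2\,dt=0\qquad\text{for all compact }J\subset I.
\end{equation}
By dominated convergence, \eqref{decay} holds if $u_x\in L^2_tH^{-1/2}$. It also holds if $|u_x|^2\in L^2_tH^{-1}$, which is the setting of \cite{NSVZ}.

\subsection*{\bfi{Frames with a spectral parameter}}
For $a\in\RR^3$ let $\sigma(a)=\sum a_j\sigma_j$, where $\sigma_j$ are the Pauli matrices. Thus $\sigma(a)\sigma(b)=(a\cdot b)I+i\sigma(a\times b)$. Consider
\begin{equation}\label{lax}
\Psi_x=A\Psi,\quad\Psi_t=B\Psi,\qquad A=\tfrac z2\sigma(u),\quad B=\tfrac z2\sigma(v)-\tfrac{iz^2}2\sigma(u).
\end{equation}
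We look for solutions that are continuous, lie in $L^\infty_tH^1_\loc$, and have time derivative in $L^1_tH^{-1}_\loc$. Mollifying in $x$ shows that the product and chain rules hold in this class. We write $M(x,y)$ for the solution of $\p_xM=AM$ with $M(y,y)=I$.

\begin{proposition}\label{pframe}
For a local weak solution $u$ and $z\in\CC$, the system \eqref{lax} has a unique solution with $\Psi(0,0)=I$. It is entire in $z$, has determinant one, and is unitary for $\kappa=0$. Moreover
\begin{equation}\label{sym}
\Psi=I+\tfrac z2\sigma(\gamma)+O(z^2),\qquad\text{where }\gamma_x=u,\quad\gamma_t=v,\quad\gamma(0,0)=0.
\end{equation}
\end{proposition}

\begin{proof}
Since $A$ and $B$ are traceless, $\adj(\Psi)\Psi'$ is constant for any two solutions. This gives $\det\Psi=1$ and uniqueness. Likewise $\Psi^*\Psi$ is constant when $\kappa=0$.

For existence, let a superscript $\ve$ denote convolution in $x$ with an even mollifier. Then
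\[
F_\ve:=A^\ve_t-B^\ve_x+[A^\ve,B^\ve]=\tfrac{iz^2}2\sigma(u^\ve_x+u^\ve\times v^\ve).
\]
We claim that $F_\ve\to0$ in $L^1_tH^{-1}_\loc$. Fix a time at which $u\in H^{1/2}_\loc$ and $|u|=1$. For compactly supported $h\in H^{1/2}\cap L^\infty$ we have $2\la u^\ve_x,hu^\ve\ra=-\la h_x,|u^\ve|^2\ra$. Here $u^\ve_x$ converges strongly in $H^{-1/2}_\loc$ and the products converge weakly in $H^{1/2}_\loc$. Hence $\la u_x,hu\ra=0$.

Now let $\varphi_\ve$ be bounded in $H^1$, with supports in a fixed compact set. Along a subsequence $\varphi_\ve\to\varphi$ uniformly. We have
\[
\la u^\ve_x+u^\ve\times v^\ve,\varphi_\ve\ra=\big\la u_x,\ (\varphi_\ve)^\ve+(\varphi_\ve\times u^\ve)^\ve\times u\big\ra .
\]
The test function on the right is bounded in $H^{1/2}$ and converges in $L^2$ to $\varphi+(\varphi\times u)\times u=(\varphi\cdot u)u$. So the pairing tends to zero. It is bounded by $C(n+n^2)$, where $n(t)$ is a local $H^{1/2}$ seminorm of $u(t)$. The claim follows by dominated convergence.

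Let $M_\ve$ be the matrix $M$ associated with $u^\ve(t)$. By Duhamel's formula,
\[
\p_tM_\ve(x,y)=B^\ve(x)M_\ve(x,y)-M_\ve(x,y)B^\ve(y)+\int_y^xM_\ve(x,x')F_\ve(x')M_\ve(x',y)\,dx'.
\]
Integrate against test functions in $x$ and $y$. In the last term $F_\ve$ is then paired with uniformly Lipschitz functions of fixed compact support, so this term disappears in the limit. The other terms converge, since $M_\ve\to M$ in $H^1_\loc$ in each variable.

Given $R\ge1$, take a smooth $\chi\ge0$ of integral one supported in $|y|\le1/(2R)$, and set $\Phi(t,x)=\int M(t;x,y)\chi(y)\,dy$. For $|z|\le R$ we have $\|\Phi(t,0)-I\|\le\frac12$, and we have shown that
\begin{equation}\label{Gamma}
\Phi_x=A\Phi,\quad\Phi_t=B\Phi-\Phi\Gamma,\qquad\Gamma(t)=\Phi(t,0)^{-1}\!\int M(t;0,y)B(t,y)\chi(y)\,dy .
\end{equation}
By \eqref{v}, $\Gamma$ is holomorphic in $z$ with an integrable majorant in $t$. Solve $Z'=\Gamma Z$ with $Z(0)=\Phi(0,0)^{-1}$. Then $\Psi=\Phi Z$ solves \eqref{lax} and is holomorphic for $|z|<R$. By uniqueness it is entire. Differentiating \eqref{lax} at $z=0$ gives \eqref{sym}, which is Sym's formula \cite{Sy}.
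\end{proof}

The \emph{direction} of $\psi\in\CC^2\setminus\{0\}$ is the unit vector $m$ with components $\psi^*\sigma_j\psi/|\psi|^2$. It satisfies $\sigma(m)\psi=\psi$, and $2|\det(\psi,\tilde\psi)|=|\psi||\tilde\psi||m-\tilde m|$. For a vector solution of $\psi_x=A\psi$ one computes
\begin{equation}\label{m}
\p_x\log|\psi|^2=\kappa\,u\cdot m,\qquad m_x=\kappa\big(u-(u\cdot m)m\big)+\tau\,m\times u .
\end{equation}
In particular $|m_x|=|z||u\times m|$. If also $\psi_t=B\psi$, then
\begin{equation}\label{mt}
\p_t\log|\psi|^2=\kappa\,(v\cdot m+2\tau\,u\cdot m).
\end{equation}
For real $z$, \eqref{m} is the bicycle equation of \cite{BLPT}, and $M$ is the hyperbolic development of \cite{HL}.

\section{The length defect}\label{defect}

In this section $u:\RR\to\Sp$ does not depend on time, $\gamma$ is a primitive of $u$, and $\kappa>0$. For an interval $J$ define the \emph{defect}
\[
\delta_J(u,z)=\min\int_J(1-u\cdot m)\,dx=\min\tfrac12\|u-m\|^2_{L^2(J)}\in[0,\infty],\qquad\delta=\delta_\RR,
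\]
where $m$ ranges over the directions of the nonzero solutions of $\psi_x=A\psi$. By \eqref{m},
\begin{equation}\label{ell}
\delta_{[a,b]}=b-a-\ell_z(a,b),\qquad\ell_z(a,b):=\kappa^{-1}\log\|M(b,a)\|^2 .
\end{equation}
By compactness of $\Sp$, $\delta_J$ is the supremum of the defects of the compact subintervals of $J$. This has three consequences. The defect is lower semicontinuous under $L^2_\loc$ convergence. The function $\kappa\delta_J$ is superharmonic in $z$, or identically infinite. Finally, since $\|M^{-1}\|=\|M\|$, the defect is also the minimum of $\int_J(1+u\cdot m)$.

\subsection*{\bfi{Comparison with Sobolev norms}}
For $r>0$ set
\[
K(u,r)^2=\int\frac{|\widehat{u_x}(\xi)|^2}{r^2+\xi^2}\,d\xi=\min_{u=f+g}\big(\|f\|_{L^2}^2+r^{-2}\|g_x\|_{L^2}^2\big).
\]
Then $K$ decreases in $r$, $rK$ increases, and for $0<s<1$ and $N\ge1$
\begin{equation}\label{K}
\int_N^\infty r^{2s-1}K(u,r)^2\,dr\simeq\int(N+|\xi|)^{2s-2}|\widehat{u_x}|^2\,d\xi .
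\end{equation}

Smooth maps are dense in $X^s$. For $s=1$ one projects a mollification onto $\Sp$. For $s<1$, divide $\RR$ into intervals $I_j$ of length $h$ and choose $c_j\in\Sp$ with $h\int_{I_j}|u-c_j|^2\le\iint_{I_j\times I_j}|u(x)-u(y)|^2$. On $I_j$ let $u_h$ run from $c_j$ to $c_{j+1}$ along a shortest arc, with a fixed smooth profile that is constant near the endpoints. Since $\|u(\cdot+y)-u\|_{L^2}\lesssim K(u,1/h)$ for $|y|\le h$, the map $u_h$ is smooth and
\[
\|u_h-u\|_{L^2}+h\|\p_xu_h\|_{L^2}\lesssim K(u,1/h).
\]
Treating $r\le1/h$ and $r\ge1/h$ separately gives $K(u_h-u,r)\lesssim K(u,r)$. Also $K(u_h-u,r)\to0$ as $h\to0$. So $u_h\to u$ in $X^s$ by \eqref{K} and dominated convergence.

\begin{proposition}\label{pdef}
1. If $\delta(u,z)<\infty$, then $u\in X^0$ and $K(u,|z|)^2\le4\delta(u,z)$. If $r>0$ and $rK(u,r)^2\le\frac1{40}$, then $\delta(u,r)\le37K(u,r)^2$.

\noindent 2. Let $u\in X^0$. Then $\delta_{(-\infty,-L]}+\delta_{[L,\infty)}\to0$ as $L\to\infty$. There is a solution $\psi_+$ of $\psi_x=A\psi$, unique up to a phase, with $e^{-\kappa x}|\psi_+|^2\to1$ as $x\to-\infty$. Its direction $m_z$ realizes $\delta$ and each $\delta_{(-\infty,x]}$, and
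\[
p_z(x):=\kappa^{-1}\log|\psi_+(x)|^2=x-\delta_{(-\infty,x]}(u,z).
\]

\noindent 3. If $u^n\to u$ in $X^0$, then $m^n_z\to m_z$ and $p^n_z\to p_z$ locally uniformly, and $\delta(u^n,z)\to\delta(u,z)$ in $[0,\infty]$.
\end{proposition}

\begin{proof}
The first inequality follows from the splitting $u=(u-m)+m$, since $|m_x|\le|z||u-m|$.

Let $u=f+g$, $H=|z|^2|f|^2+|g_x|^2$ and $w=m-g=(m-u)+f$. By \eqref{m},
\[
\p_x|w|^2\le-2\kappa|u\times m|^2+2|z||f||u\times m|+2|w||g_x|.
\]
Where $|w|\le\frac12$ we have $|w|^2\le3|u\times m|^2+2|f|^2$. This is clear if $|f|\ge\frac12$. Otherwise $|u-m|\le1$, and then $|u\times m|^2\ge\frac34|u-m|^2$. Young's inequality now gives
\begin{equation}\label{ode}
\p_x|w|^2+\tfrac\kappa6|w|^2\le\tfrac6\kappa H\qquad\text{where }|w|\le\tfrac12 .
\end{equation}
If $|w(a)|\le\frac14$ and $\int_a^bH\le\kappa/40$, a continuity argument yields
\begin{equation}\label{boot}
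\sup_{[a,b]}|w|^2\le|w(a)|^2+\frac6\kappa\int_a^bH,\qquad\int_a^b(1-u\cdot m)\le\frac6\kappa|w(a)|^2+\frac{37}{\kappa^2}\int_a^bH .
\end{equation}

The choice $m(a)=u(a)$ gives $w(a)=f(a)$. Taking $a$ large with $f(a)$ small proves the assertion on $[L,\infty)$. Letting instead $a\to-\infty$ with $f(a)\to0$, we obtain in the limit a solution that satisfies \eqref{boot} with $a=-\infty$ and $w(a)=0$. This proves the rest of 1, the assertion on $(-\infty,-L]$, and, by \eqref{m}, the existence of $\psi_+$. Any solution with $\int_{-\infty}^0(1-u\cdot m)<\infty$ tends to zero at $-\infty$. Its determinant with $\psi_+$ therefore vanishes, and 2 follows.

For 3, split $u^n=f^n+g^n$ with $f^n\to f$ and $g^n_x\to g_x$ in $L^2$. Then $g^n\to g$ locally uniformly. By \eqref{boot}, $\int_{-\infty}^{-L}(1-u^n\cdot m^n_z)\to0$ as $L\to\infty$, uniformly in $n$. Hence every locally uniform limit of the equi-Lipschitz maps $m^n_z$ equals $m_z$, and $p_z^n\to p_z$. If $\delta(u,z)=\infty$ we conclude by lower semicontinuity. Otherwise $m_z-g\in H^1$ tends to zero at $+\infty$. Then \eqref{boot} on $[L,\infty)$ shows that $\limsup_n\int_L^\infty(1-u^n\cdot m^n_z)\to0$ as $L\to\infty$, which completes the proof.
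\end{proof}

\subsection*{\bfi{Means over half circles}}
For a function $D$ on the half plane $\kappa>0$ put
\[
\la D\ra_R=\frac2\pi\int_{-\pi/2}^{\pi/2}D(Re^{i\phi})\cos^2\phi\,d\phi .
\]
Thus $\la1\ra_R=1$ and $\la1/\kappa\ra_R=4/(\pi R)$. The Poisson kernel of the half disc on its arc is
\[
\frac2\pi\,\frac{(R^2-|z|^2)R\,\kappa\cos\phi}{|Re^{i\phi}-z|^2\,|Re^{i\phi}+\bar z|^2}.
\]
After division by $2\kappa\cos\phi/(\pi R)$, it tends to $1$ as $z\to0$ and is at least $\frac4{27}$ for $|z|\le R/2$. The maximum principle gives two inequalities. If $V$ is continuous and subharmonic in $\CC$ and vanishes for $\kappa=0$, then
\begin{equation}\label{sub}
\limsup_{r\downarrow0}V(r)/r\le\la V/\kappa\ra_R .
\end{equation}
If $\kappa D$ is nonnegative and superharmonic for $\kappa>0$, then
\begin{equation}\label{super}
\la D\ra_R\le7D(z_0)\quad\text{for }R\ge2|z_0|,\qquad\text{and}\qquad\lim_{R\to\infty}\la D-\inf D\ra_R=0 .
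\end{equation}
The limit follows by applying the inequality to $D-\inf D$.

\subsection*{\bfi{Reduced filaments}}
An arc $\gamma|_{[a,b]}$ with $a<b$ is \emph{tree-like} if it equals $\Pi\circ h$, where $h$ is a closed path in an $\RR$-tree and $\Pi$ is continuous. The simplest example is an arc followed by its reversal. All iterated integrals of a rectifiable tree-like arc vanish \cite{HL}, \cite[Theorem 1.1]{BGLY}. The power series of $M(b,a)$ in $z$ then shows that $M(b,a)=I$. We call $\gamma$ \emph{reduced} if it has no tree-like arc, and set
\[
\G=\{u\in X^0\ ;\ \gamma\text{ is reduced}\}.
\]

\begin{proposition}\label{ptree}
A map $u\in X^0$ belongs to $\G$ if and only if $\inf_z\delta(u,z)=0$.
\end{proposition}

\subsection*{Remark}
For a compact arc this is a version of the length conjecture of Hambly and Lyons. See \cite{BG} and the recent paper \cite{Me} on that conjecture, and \cite{Bo} for a related use of developments and trees. We claim no novelty for that part.

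\begin{proof}
A tree-like arc on $[a,b]$ gives $\delta\ge b-a$ for all $z$, by \eqref{ell}.

For the converse, note that $\kappa\ell_z(a,b)$ is the distance between the cosets of $M(a,0)$ and $M(b,0)$ in the hyperbolic space $SU(2)\backslash SL_2(\CC)$. This space is Gromov hyperbolic. So there is an absolute constant $C_0$ such that, for any four points,
\begin{equation}\label{four}
\ell_z(a,c)+\ell_z(b,d)\le\max\{\ell_z(a,b)+\ell_z(c,d),\ \ell_z(a,d)+\ell_z(b,c)\}+C_0/\kappa .
\end{equation}
Let $\rho=\sup_z\ell_z$. Letting $z\downarrow0$ along the real axis, and applying \eqref{super} to $\delta_{[a,b]}$, we find
\begin{equation}\label{rho}
|\gamma(b)-\gamma(a)|\le\rho(a,b)\le|b-a|,\qquad\lim_{R\to\infty}\la\rho(a,b)-\ell_z(a,b)\ra_R=0 .
\end{equation}
Thus $\rho$ is a pseudometric that satisfies \eqref{four} with $C_0=0$. The associated metric space is connected, so it is an $\RR$-tree \cite[Chapter 2]{Ch}. By \eqref{rho}, $\gamma$ factors through the quotient map $h$.

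Suppose that $\gamma$ is reduced. Then $h$ is injective, so it traverses geodesics monotonically, and $\rho$ is additive over partitions. Hence $\rho(a,b)$ is at least the length $b-a$ of the arc. This means that $\la\delta_{[a,b]}\ra_R\to0$ for every compact interval.

It remains to attach the ends. Let $a<b<c<d$ with $c-b=1$, and put $E=\delta_{[a,c]}+\delta_{[b,d]}+C_0/\kappa$. If $E<2$, the maximum in \eqref{four} must be the second term, and therefore $\delta_{[a,d]}\le E$. Given $0<\ve<\frac1{10}$, choose $L$ so that the defects of $(-\infty,-L]$ and $[L,\infty)$ at $z=1$ are at most $\ve$. By \eqref{super}, for large $R$,
\[
\big\la\delta_{(-\infty,-L]}+\delta_{[-L-1,L+1]}+\delta_{[L,\infty)}+2C_0/\kappa\big\ra_R\le15\ve .
\]
At some $z$ the sum itself is at most $15\ve$. Gluing twice gives $\delta(u,z)\le15\ve$.
\end{proof}

\section{Maps into $\Sp$}\label{sphere}

\subsection*{\bfi{Stability of the filament}}
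The following estimate compares any two weak solutions with data in $X^0$.

\begin{proposition}\label{pstab}
1. Let $u$ be a smooth solution. Then $\delta(u(t),z)$ is conserved, and the function $p=p_z$ of $u(t)$ satisfies
\begin{equation}\label{p}
p_x=u\cdot m_z,\qquad p_t=v\cdot m_z-2\tau(1-p_x).
\end{equation}
2. Let $u,\tilde u$ be weak solutions with data $u_0,\tilde u_0\in X^0$, and let $\gamma,\tilde\gamma$ be given by \eqref{sym}. If $\operatorname{Re}z_0>0$ and $R\ge\max(1,2|z_0|)$, then
\begin{equation}\label{stab}
|\gamma-\tilde\gamma|(t,x)\le7\delta(u_0,z_0)+7\delta(\tilde u_0,z_0)+\frac2R+Ce^{R|x|+R^2|t|}\int\frac{|u_0-\tilde u_0|}{1+y^2}\,dy,
\end{equation}
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $u$ be a weak solution, and let $\psi\ne0$ be a vector solution of \eqref{lax} with direction $m$ at $t=0$. Suppose that $u_0\mp m$ is square integrable near one end of $\RR$. We claim that, along a sequence $y_k$ tending to that end,
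\begin{equation}\label{end}
|\psi(t,y_k)|^2/|\psi(0,y_k)|^2\to e^{\pm2\kappa\tau t}.
\end{equation}
Choose $y_k$ so that $\pm m(y_k)\to c\in\Sp$, and let $u_k=u(\cdot,\cdot+y_k)$. Since $m_x$ is square integrable near that end, $u_k(0)\to c$ in $L^2(-1,1)$. By \eqref{v} and \eqref{decay}, $v_k\to0$ in $L^1_tH^{-1}(-1,1)$. The equation then gives $u_k(t)\rightharpoonup c$ on $(-1,1)$ for every $t$. Hence in \eqref{Gamma} we have $M_k(t;0,y)\to e^{-zy\sigma(c)/2}$, and $\Gamma_k\to-\frac{iz^2}2\sigma(c)$ in $L^1_t$. By uniqueness of frames,
\[
\Psi(t,y_k)\Psi(0,y_k)^{-1}=\Phi_k(t,0)Z_k(t)\to e^{-iz^2t\sigma(c)/2}.
\]
The direction of $\psi(0,y_k)$ tends to $\pm c$, so \eqref{end} follows.

Extend the solution $\psi_+$ of $u_0$ in time by $\psi_+(t,x)=\Psi(t,x)\psi_+(0)$. The function $e^{-\kappa x}|\psi_+|^2$ is nonincreasing in $x$, and by \eqref{end} it tends to $e^{2\kappa\tau t}$ at $-\infty$. For a smooth solution this gives $\log|\psi_+|^2=\kappa(p+2\tau t)$, and \eqref{p} follows from \eqref{m} and \eqref{mt}. If $\delta$ is finite at one time, then \eqref{end} at $+\infty$ shows that it is constant. This proves 1.

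For 2 we may assume that both defects are finite at $z_0$. By \eqref{super}, $\delta=\delta(u_0,z)$ and $\tilde\delta=\delta(\tilde u_0,z)$ are finite for a.e.\ $z$ on the half circle $|z|=R$. Fix such a $z$. Let $\psi_-$ be a solution with $\int(1+u_0\cdot m_-)=\delta$, normalized by $e^{\kappa x}|\psi_-|^2\to1$ at $+\infty$, and extend it in time as before. Monotonicity and \eqref{end} give
\begin{equation}\label{jost}
|\psi_\pm(t,x)|^2\le e^{\pm\kappa(x+2\tau t)} .
\end{equation}
The matrix $Y=(\psi_+,\psi_-)$ has constant determinant. At $t=0$ the sum of the two directions is Lipschitz and square integrable, so it tends to zero at $+\infty$. Evaluating there, we get $|\det Y|^2=e^{-\kappa\delta}$.

Define $\tilde Y$ in the same way, and put $W=\Psi\tilde\Psi^{-1}$. Then
\[
W=\frac{Y\,N\adj\tilde Y}{\det Y\,\det\tilde Y},\qquad
N=\begin{pmatrix}\det(\tilde\psi_+,\psi_-)&\det(\tilde\psi_-,\psi_-)\\ \det(\psi_+,\tilde\psi_+)&\det(\psi_+,\tilde\psi_-)\end{pmatrix}\Bigg|_{t=x=0}.
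\]
Let $\eta=|N_{12}|+|N_{21}|$. The rows of $\adj\tilde Y$ have norms $|\tilde\psi_-|$ and $|\tilde\psi_+|$. So the exponentials in \eqref{jost} cancel in the two diagonal terms, and
\begin{equation}\label{W}
\|W\|\le e^{\kappa(\delta+\tilde\delta)/2}\big(2+\eta\,e^{R|x|+R^2|t|}\big).
\end{equation}
Integrating $\p_x\det(\psi_\pm,\tilde\psi_\pm)=\det((A-\tilde A)\psi_\pm,\tilde\psi_\pm)$ from $\mp\infty$ gives
\[
\eta\le\frac R2\int|u_0-\tilde u_0|e^{-\kappa|y|}\,dy,\qquad\text{hence}\qquad\la\eta/\kappa\ra_R\le C\int\frac{|u_0-\tilde u_0|}{1+y^2}\,dy .
\]
By Proposition \ref{pframe}, $V=\log\|W\|^2$ is continuous and subharmonic, vanishes for $\kappa=0$, and satisfies $V(r)/r\to|\gamma-\tilde\gamma|$ as $r\downarrow0$. By \eqref{W}, on the half circle,
\[
V\le\kappa(\delta+\tilde\delta)+2\log2+\eta\,e^{R|x|+R^2|t|}.
\]
Now \eqref{sub} and \eqref{super} give \eqref{stab}.
\end{proof}

\subsection*{\bfi{The domain of the flow}}

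\begin{theorem}\label{main}
For $u_0\in X^0$ the following are equivalent.
\begin{enumerate}
\item[(a)] The filament of $u_0$ is reduced.
\item[(b)] For every sequence of smooth maps converging to $u_0$ in $X^0$, the corresponding solutions converge in $C([-T,T],X^0)$ for all $T$.
\item[(c)] For one such sequence and one $T>0$, the solutions converge in $C([0,T],X^0)$.
\end{enumerate}
The limits define a jointly continuous group $S:\RR\times\G\to\G$ which conserves $\delta(\cdot,z)$. Every weak solution with data $u_0\in\G$ equals $S_tu_0$.
\end{theorem}

\subsection*{Remarks}
1) A locally injective path in a tree is injective, so locally injective filaments are reduced. Thus $\G$ contains every continuous map in $X^0$. It also contains every $u_0$ whose derivative is a finite measure and which has no jump between antipodal points. No smallness is required.

2) The self-similar solutions of \cite{GRV} satisfy $|u_x|=at^{-1/2}$, and they differ from their limits at $\pm\infty$ by $O(\sqrt t/|x|)$. By interpolation $[u(t)]_y^2\lesssim\min(t^{-1/2},|y|^{-1})$, so they are weak solutions. Hence each is the only weak solution issuing from its corner, and the evolutions of all smoothings of the corner converge to it.

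3) For $u_0\in\G\setminus X^{1/2}$ we do not claim that $S_tu_0\in L^2_tH^{1/2}_\loc$. In that range it is a solution in the sense of (b), which is the sense used for (NLS) in \cite{HKV}.

\begin{proof}
\emph{Construction of the flow.} Let $u_0\in\G$, and let smooth maps $u_0^n$ converge to $u_0$ in $X^0$. By Propositions \ref{pdef} and \ref{ptree},
\begin{equation}\label{tight}
u^n_0\to u_0\ \text{ in }L^2_\loc,\qquad\inf_z\limsup_n\delta(u_0^n,z)=0 .
\end{equation}
In \eqref{stab}, choose first $z_0$, then $R$, and then the indices large. This shows that $\gamma^n$ converges locally uniformly to some $\gamma$, which does not depend on the sequence. It also shows that $\gamma$ is the filament of any weak solution with data $u_0$. Put $S_tu_0=\gamma_x(t)$.

Let $t_n\to t$. For each $\ve>0$ there is $z$ such that, for large $n$, $u^n(t_n)$ is within $\ve$ in $L^2$ of a $|z|$-Lipschitz map into $\Sp$. Indeed, the defect is conserved. So $\{u^n(t_n)\}$ is precompact in $L^2_\loc$, and it converges there to $S_tu_0$. Therefore $S_tu_0$ takes values in $\Sp$, and $\delta(S_tu_0,z)\le\delta(u_0,z)$ by lower semicontinuity. In particular $S_tu_0\in\G$.

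The estimate \eqref{stab} passes to the limit, so it holds for all orbits in $\G$. We may then repeat the argument just given: $S_{t_n}u_0^n\to S_tu_0$ in $L^2_\loc$ whenever $u_0^n,u_0\in\G$ satisfy \eqref{tight}. Apply this to the sequence $S_{t'}u_0^n$, with $u_0^n$ smooth as above. We obtain $S_tS_{t'}=S_{t+t'}$. Reversing time now gives $\delta(S_tu_0,z)=\delta(u_0,z)$.

Finally let $u_0^n\to u_0$ in $\G$, and set $w^n=S_{t_n}u_0^n$ and $w=S_tu_0$. Fix $z$ with $\delta(u_0,z)<\infty$. We know that $w^n\to w$ in $L^2_\loc$ and that $\delta(w^n,z)\to\delta(w,z)$. By Fatou's lemma and Proposition \ref{pdef}, the minimizing directions $m^n$ converge locally uniformly to the minimizing direction $m$ of $w$. Thus $w^n-m^n\to w-m$ locally, and the $L^2$ norms converge. So the convergence holds in $L^2(\RR)$. The formula for $m_x$ in \eqref{m} is unchanged when $u$ is replaced by $u-m$, hence $m^n_x\to m_x$ in $L^2(\RR)$. Therefore $w^n\to w$ in $X^0$. This proves joint continuity, and that (a) implies (b). By density, (b) implies (c).

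\smallskip
\emph{Proof that {\rm(c)} implies {\rm(a)}.} Let $u\in C([0,T],X^0)$ be the limit. Its defect is conserved, by Proposition \ref{pdef}. By Proposition \ref{ptree} it suffices to find one $t$ with $u(t)\in\G$. Let $p_*(t,x)=\sup_zp_z(t,x)$, which is $1$-Lipschitz in $x$. A tree-like arc on $[a,b]$ at time $t$ would give $p_z(t,a)=p_z(t,b)$ for all $z$. So it suffices to find $t$ with $\p_xp_*(t,\cdot)=1$ a.e.

We first show that $\p_xp_*=\pm1$ a.e., for each $t$. By \eqref{super}, $\la p_*-p_z\ra_R\to0$ at each point. Apply \eqref{four} to the points $a,x-h,x,x+h$ and let $a\to-\infty$:
\[
p_z(x)+\ell_z(x-h,x+h)\le\max_\pm p_*(x\pm h)+h+C_0/\kappa .
\]
Taking means and using \eqref{rho}, we get
\[
p_*(x)+|\gamma(x+h)-\gamma(x-h)|\le\max_\pm p_*(x\pm h)+h.
\]
As $h\to0$ this gives $|\p_xp_*|\ge1$ wherever $p_*$ and $\gamma$ are differentiable and $|\gamma_x|=1$.

For $R\ge2$ we have $\la p_*-p_z\ra_R\le7(x-p_1(t,x))\lesssim1+|x|$. By dominated convergence we can choose $z_j\to\infty$ with
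\[
\frac\pi6\le\arg z_j\le\frac\pi3,\qquad\int_0^T\!\!\int(p_*-p_{z_j})e^{-|x|}\,dx\,dt\le2^{-j}.
\]
For a.e.\ $t$ it follows that $p_{z_j}(t)\to p_*(t)$ locally uniformly. Call these times \emph{good}. At a good time $\p_xp_{z_j}=u\cdot m_{z_j}$ converges weakly to a function of modulus one. Since it is bounded by one,
\begin{equation}\label{strong}
\p_xp_{z_j}\to\p_xp_*\quad\text{and}\quad u\times m_{z_j}\to0\qquad\text{in }L^2_\loc .
\end{equation}

We now use the equation. Let $p,m$ and $\tilde p,\tilde m$ correspond to two parameters $z$ and $\tilde z$. For a smooth solution, \eqref{p} and the identity $v\times u=u_x$ give
\begin{equation}\label{jac}
p_t\tilde p_x-p_x\tilde p_t=u_x\cdot(m\times\tilde m)-2\tau(1-p_x)\tilde p_x+2\tilde\tau(1-\tilde p_x)p_x .
\end{equation}
Let $Q=[t_1,t_2]\times[-N,N]$ and $\beta\in C_0^\infty(\RR)$, and suppose that $\tilde p(t,\pm N)\notin\supp\beta$ for $t_1\le t\le t_2$. Multiply \eqref{jac} by $\beta(\tilde p)$ and integrate over $Q$. The left side gives $\int p\,\beta(\tilde p)\tilde p_x\,dx\big|_{t_1}^{t_2}$. In the term containing $u_x$, integrate by parts and use $|m_x|=|z||u\times m|$. We find
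\[
|\tau|\,\Big|\iint_Q(1-p_x)\beta(\tilde p)\tilde p_x\Big|\le C\Big(1+\max_{i=1,2}\sup_{|x|\le N}|p(t_i,x)|+|z|\iint_Q|u\times m|\Big),
\]
where $C$ depends only on $Q$, $\beta$ and $\tilde z$. By Proposition \ref{pdef} this inequality also holds for the limit $u$. Take $t_1,t_2$ good and $z=z_j$, divide by $|z_j|$, and let $j\to\infty$. By \eqref{strong}, $\iint_Q(1-\p_xp_*)\beta(\tilde p)\tilde p_x=0$. The condition on $\tilde p(t,\pm N)$ is open in $t$. Hence, for a.e.\ $t$ that satisfies it,
\begin{equation}\label{zero}
\int_{-N}^N(1-\p_xp_*)\,\beta(\tilde p)\,\tilde p_x\,dx=0 .
\end{equation}

For each bounded open interval with rational endpoints choose one $\beta\ge0$ that is positive exactly there. Fix a good $t$ outside the exceptional sets for all these $\beta$, all integers $N$ and all $\tilde z=z_k$. Let $k\to\infty$. By \eqref{strong}, \eqref{zero} holds with $\tilde p=p_*$ whenever $p_*(t,\pm N)\notin\supp\beta$. The integrand is now $-2\beta(p_*)$ where $\p_xp_*=-1$, and zero elsewhere. So, up to a null set, $\{|x|\le N\,;\,\p_xp_*=-1\}$ lies in the two level sets $\{p_*=p_*(t,\pm N)\}$. On a level set $\p_xp_*=0$ a.e. Therefore $\p_xp_*=1$ a.e.
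\end{proof}

\subsection*{\bfi{The critical Sobolev space}}

\begin{theorem}\label{sob}
Let $\frac12\le s\le1$. Every $u_0\in X^s$ has a global weak solution $u\in C(\RR,X^s)$ with $\sup_t\|u_x(t)\|_{H^{s-1}}<\infty$. On any time interval it is the only weak solution with this data. The map $(t,u_0)\mapsto u(t)$ is continuous from $\RR\times X^s$ to $X^s$.

If $0\le s<\frac12$ and $T>0$, the solution map has no continuous extension from smooth data to a map $X^s\to C([0,T],X^0)$.
\end{theorem}

\subsection*{Remark}
In particular, uniqueness holds among all distributional solutions with $u_x\in L^2_tH^{-1/2}$. No Strichartz norm or energy inequality is assumed.

\begin{proof}
Let $\frac12\le s<1$, and let $\mathcal K\subset X^s$ be compact. For $r\ge1$ we have $r/(r^2+\xi^2)\le(1+\xi^2)^{-1/2}$. Hence $rK(u_0,r)^2\to0$ as $r\to\infty$, uniformly on $\mathcal K$. By Propositions \ref{pdef} and \ref{ptree}, $\mathcal K\subset\G$. Moreover there is $r_0=r_0(\mathcal K)$ such that, for all $t$ and all $r\ge r_0$,
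\begin{equation}\label{equi}
K(S_tu_0,r)^2\le4\delta(S_tu_0,r)=4\delta(u_0,r)\le148K(u_0,r)^2 .
\end{equation}
By \eqref{K}, $\p_xS_tu_0$ is bounded in $H^{s-1}$ and its high frequency tails are small, uniformly for $t\in\RR$ and $u_0\in\mathcal K$. So continuity in $X^0$ implies continuity in $X^s$.

For $s=1$, smooth approximation gives $\|\p_xS_tu_0\|_{L^2}\le\|\p_xu_0\|_{L^2}$, and the group property gives equality. Continuity in $X^1$ follows from weak convergence and convergence of norms.

In all cases $S_tu_0$ is a limit of smooth solutions in $C_tX^{1/2}$, so $u\times u_x$ passes to the limit. Thus $S_tu_0$ is a weak solution. It is unique by Theorem \ref{main}.

For $s<\frac12$, let $u_0=-c$ on $[0,1]$ and $u_0=c$ elsewhere, with $c\in\Sp$. This map lies in $X^s$ and is a limit there of smooth maps. Its filament is tree-like on $[-1,1]$, so (c) fails.
\end{proof}

\subsection*{\bfi{Equivalence with NLS}}
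We use \cite[Theorems 1.1 and 1.2]{HKV}. For $\sigma>-\frac12$, the flow of (NLS) extends from the Schwartz class to a jointly continuous map $\RR\times H^\sigma\to H^\sigma$. The solution also depends continuously on its data as an element of $L^2_\loc(\RR^2)$. We call these solutions the $H^\sigma$ solutions of (NLS).

\begin{theorem}\label{equiv}
Let $\frac12<s\le1$.

\noindent 1. For every weak solution $u$ with $u(0)\in X^s$ there are a frame $e\in C_tH^s_\loc$ and an $H^{s-1}$ solution $q$ of (NLS) such that (FS) holds in distributions.

\noindent 2. Every $H^{s-1}$ solution $q$ arises in this way from a weak solution $u\in C(\RR,X^s)$, which is unique up to rotations of $\Sp$.
\end{theorem}

\begin{proof}
At a fixed time, $q$ and the value of $F=(u,e,u\times e)$ at $x=0$ determine $F$ through the first line of (FS). Conversely, $u$ and $e(0)$ determine $e$ through $e_x=(u\times u_x)\times e$, and then $q$. Both are linear systems with skew-symmetric coefficients in $H^{s-1}$.

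Since $s>\frac12$, the product $H^s\times H^{s-1}\to H^{s-1}$ is continuous, and the dilation $\Omega\mapsto\lambda\Omega(\lambda\,\cdot)$ makes such a coefficient small as $\lambda\to0$. After this dilation the systems are solved by contraction in $H^s$ on unit intervals. They preserve Euclidean length. So the solutions are bounded in $H^s$ uniformly over unit intervals, and they depend continuously on the data in $H^s_\loc$. They therefore act on $H^{s-1}(\RR)$ as bounded multipliers which depend continuously on the data in the strong operator topology. It follows that $(q,F(0))\mapsto(u,e(0))$ is a homeomorphism for the topologies of $H^{s-1}$ and $X^s$.

Let $(q_0,F_0(0))$ and $(u_0,e_0(0))$ correspond in this way. We may assume that $q_0\ne0$. Take Schwartz functions $q_0^n\to q_0$ in $H^{s-1}$. Let $F^n$ be the smooth solutions of (FS) with $F^n(0,0)=F_0(0)$, given by \cite[Proposition 3.1]{NSVZ}. By Theorem \ref{sob}, $u^n\to u=S_tu_0$ in $C_tX^s$. Also $q^n\to q$ in $C_tH^{s-1}\cap L^2_\loc$.

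If $t_n\to t$, each limit point of $e^n(t_n,0)$ defines a parallel frame in which $u_x(t)$ has coordinate $q(t)$. There is only one such frame, because $u(t)$ is not constant. Hence $F^n\to F$ in $C_tH^s_\loc$, and then $F^n_x\to F_x$ in $L^2_\loc(\RR^2)$. Writing $q_xF=(qF)_x-qF_x$, we can pass to the limit in (FS). Both assertions now follow from the uniqueness in Theorem \ref{sob}.
\end{proof}

\section{Epilogue}\label{epi}

On the circle $\TT=\RR/\mathbb Z$ there are no ends at which to apply \eqref{end}. At the critical regularity an estimate of the flux in \eqref{mt} takes its place.

\begin{theorem}
Let $\frac12\le s\le1$. Every $u_0\in H^s(\TT,\Sp)$ has a solution in $C(\RR,H^s)\cap L^\infty(\RR,H^s)$, which depends jointly continuously on $(t,u_0)$. It is the only periodic local weak solution with this data.
\end{theorem}

\subsection*{Remark}
The flow on $\TT$ is discontinuous for weak convergence in $H^{1/2}$ \cite{JS12}, so the lower bound on $s$ is sharp. Closed polygons are not covered by this theorem.

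\begin{proof}
Let $\mu^{\pm1}$, with $|\mu|\ge1$, be the eigenvalues of $M=M(1,0)$. Define
\[
\delta(u,z)=1-\kappa^{-1}\log|\mu|^2=\lim_{k\to\infty}2^{-k}\delta_{[0,2^k]}(u,z).
\]
The limit is increasing, so $\kappa\delta$ is nonnegative and superharmonic. Unit eigenvectors give solutions $\psi_\pm$ whose directions $m_\pm$ are periodic and satisfy $\int_0^1(1\mp u\cdot m_\pm)=\delta$. Define $K$ by Fourier series. Then $K(u,|z|)^2\le4\delta(u,z)$ as before. For periodic $H$ and $\kappa\ge1$, \eqref{ode} bounds $|w|^2$ on $[a,\infty)$ by $|w(a)|^2+C\kappa^{-1}\int_0^1H$, provided this is less than $\frac14$. Averaging over long intervals, we get $\delta(u,r)\le37K(u,r)^2$ when $r\ge1$ and $rK(u,r)^2$ is small.

For a periodic local weak solution, uniqueness of frames gives $\Psi(t,x+1)=\Psi(t,x)M$, where $M$ belongs to $u_0$. So $\delta$ is conserved, and \eqref{equi} holds for $u(t)$ whenever $|u(t)|=1$, hence for a.e.\ $t$. Let the data range over a compact set $\mathcal K\subset H^{1/2}$, and put
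\[
\ve_R=\frac1R+\sup_{u_0\in\mathcal K}\int_{R/4}^\infty K(u_0,r)^2\,dr .
\]
Then $\ve_R\to0$. For large $R$, \eqref{K}, \eqref{super} and \eqref{equi} give
\[
\sum_\xi\frac{|\widehat{u_x}(t,\xi)|^2}{R+|\xi|}\lesssim\ve_R,\qquad\la R\delta\ra_R\le7R\,\delta(u_0,R/2)\lesssim\ve_R .
\]

Let $|z|=R$ and $\|f\|_R^2=\sum(R+|\xi|)|\hat f|^2$. Since $\|u\mp m_\pm\|_{L^2}^2=2\delta$ and $\|\p_xm_\pm\|^2_{L^2}\le2R^2\delta$, splitting frequencies at $R$ gives $\|u\mp m_\pm\|_R^2\lesssim R\delta+\ve_R$. By interpolation, multiplication by the $R$-Lipschitz maps $m_\pm$ is uniformly bounded in this norm. Therefore
\[
|\la v,m_\pm\ra|=|\la u_x,m_\pm\times(u\mp m_\pm)\ra|\lesssim R\delta+\ve_R .
\]
Integrate \eqref{mt} over a period and in time. The oscillation of $\kappa^{-1}\log|\psi_\pm|^2\mp x$ on $[0,1]$ is $\delta$. So for $0\le x\le1$ we obtain, in place of \eqref{jost},
\[
\kappa^{-1}\log|\psi_\pm(t,x)|^2\le\pm(x+2\tau t)+C(1+|t|)(R\delta+\ve_R).
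\]

Next we bound $\det Y$ from below. The projection $(M-\mu^{-1})/(\mu-\mu^{-1})$ has norm $1/|\det Y|$, and $\|M\|\le e^{\kappa/2}$. Hence
\[
|\det Y|^2\ge e^{-\kappa D},\qquad\kappa D:=-\log\big|\tfrac14e^{-z}\big((\tr M)^2-4\big)\big|.
\]
The function $\kappa D$ is nonnegative and superharmonic, and $D(R/2)\le\delta(u_0,R/2)+C/R$. Thus $\la D\ra_R\lesssim\ve_R$.

Now let $u^n,\tilde u^n$ be periodic local weak solutions whose data converge to $u_0$ in $H^{1/2}$. The entire function $\tr M$ of $u_0$ is not constant, so it is real at only finitely many points of $|z|=R$. At the other points $|\mu|>1$ and the eigenlines converge. Hence $\eta\to0$ there, while $\eta\le2$ everywhere. Inserting these bounds in the formula for $W$ and applying \eqref{sub}, we get
\[
\limsup_{n\to\infty}\ \sup_{|t|\le T,\ 0\le x\le1}|\gamma^n-\tilde\gamma^n|\lesssim(1+T)\ve_R .
\]
Letting $R\to\infty$ shows that the left side vanishes. This proves uniqueness.

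Smooth periodic data are dense, by the construction in Section \ref{defect}, and have global smooth solutions \cite{SSB,JS12}. The last estimate shows that the filaments of smooth approximations converge. For $s<1$, \eqref{equi} upgrades this to convergence of the maps in $C_tH^s$, which gives existence and the uniform bound. The same two estimates give continuous dependence. For $s=1$ one uses the energy as in Theorem \ref{sob}.
\end{proof}

\end{document}
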